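\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{uw}[tw]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\trho}{\widetilde{\rho}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\Lip}{Lip}

\title{Minimal self-joinings and mild mixing\\ for smooth flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

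\begin{document}
\maketitle

\begin{abstract}
We prove that, over almost every interval exchange transformation (IET), every special flow whose roof has symmetric logarithmic singularities at the discontinuities has minimal self-joinings. This implies the finite extension property for joinings, which Kanigowski and Ku\l{}aga-Przymus derived from a Ratner-type property for the null set of IETs of bounded type. We also prove mild mixing over every ergodic IET, with no Diophantine or symmetry assumption. Hence, in each genus greater than one, a typical minimal locally Hamiltonian flow with simple saddles is mildly mixing, has no proper non-trivial factors, and is disjoint from all its rescalings by real numbers of modulus different from one.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
We study joinings of smooth area-preserving flows on closed orientable surfaces. Suppose that all fixed points are simple saddles and that there are no saddle connections. The flow is then minimal, and it is isomorphic to a special flow over an IET under a roof with symmetric logarithmic singularities. Ulcigrai proved that a typical flow of this kind is weakly mixing~\cite{U09} and not mixing~\cite{U11}, although mixing examples exist~\cite{CW}. For IETs of bounded type, Kanigowski and Ku\l{}aga-Przymus~\cite{KK} established the switchable Ratner property. From it they deduced a strong restriction on joinings, and mild mixing.

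IETs of bounded type form a null set. We obtain both conclusions for typical flows, and we sharpen the first to a complete description of the self-joinings.

\subsection{Ratner's property, joinings and mixing}
Ratner~\cite{Ra} classified the joinings of horocycle flows using the slow drift of nearby orbits along the flow direction. Versions of her property were brought to special flows by Fr\k{a}czek and Lema\'nczyk~\cite{FL06} and by Fayad and Kanigowski~\cite{FK}. They imply the \emph{finite extension of joinings} (FEJ) property. In the absence of partial rigidity, this upgrades weak mixing to mild mixing~\cite{FL06}. For \emph{asymmetric} logarithmic singularities, a switchable Ratner property holds over almost every IET~\cite{KKU}. In the symmetric case, the argument of~\cite{KK} needs to know that an orbit cannot pass very near the discontinuities both in its near future and in its near past. For a typical IET this fails at infinitely many scales.

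\emph{Minimal self-joinings} is a stronger property than FEJ. Among special flows over rotations, it was obtained by Fr\k{a}czek and Lema\'nczyk~\cite{FL09a} for certain von Neumann flows of bounded type, and by Zhai~\cite{Zh} for typical Arnol'd flows.

For the flows considered here, the closest recent results are the following. Fr\k{a}czek, Kanigowski and Ulcigrai~\cite{FKU} showed that the spectrum is typically singular and that typical pairs of flows are spectrally disjoint. Berk and Ulcigrai~\cite{BU} showed that rational rescalings of different moduli of a typical flow are disjoint. Kanigowski, Okunev and Zelada~\cite{KOZ} proved weak mixing over every ergodic IET. To our knowledge, neither FEJ nor mild mixing was known for typical flows in this class.

\subsection{Main result and its consequences}
The two classes of roof functions below are defined in Section~\ref{se:roof}. Both require a singularity on each side of each discontinuity.

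\begin{tw}\label{main}
Let $\pi$ be irreducible, on $d\geq2$ letters. For Lebesgue almost every $\lambda$, and for every $f$ with symmetric logarithmic singularities at the discontinuities of $T=T_{\pi,\lambda}$, the special flow $\cT=(T^f_t)_{t\in\R}$ has minimal self-joinings. That is, its only ergodic self-joinings are the product measure and the measures carried by the graphs of the maps $T^f_t$.
\end{tw}

One ingredient of the proof needs no arithmetic condition, and it gives our second result.

\begin{tw}\label{mild}
Let $T$ be an ergodic IET and let $f$ have at least logarithmic singularities at the discontinuities of $T$. Then $(T^f_t)_{t\in\R}$ is mildly mixing and is not partially rigid.
\end{tw}

These are the hypotheses under which weak mixing is proved in~\cite[Theorem~A$'$]{KOZ}. They allow asymmetric and power singularities.

\begin{wn}\label{cons}
Let $\cT$ be as in Theorem~\ref{main}. Then:
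\begin{enumerate}[(i)]
\item $\cT$ has the FEJ property;
\item $\cT$ commutes only with its own time-$t$ maps, and has no proper non-trivial factors;
\item for all non-zero real $\xi,\xi'$ with $|\xi|\neq|\xi'|$, the flows $(T^f_{\xi t})_{t\in\R}$ and $(T^f_{\xi' t})_{t\in\R}$ are disjoint.
\end{enumerate}
\end{wn}

Part (iii) removes the rationality assumption from the main theorem of~\cite{BU}. For flows on surfaces we get the following.

\begin{wn}\label{surf}
\begin{enumerate}[(i)]
\item On a closed orientable surface of genus at least two, a typical minimal locally Hamiltonian flow with only simple saddles has minimal self-joinings and the properties in Corollary~\ref{cons}.
\item Let a smooth area-preserving flow on a closed orientable surface have a finite non-empty set of fixed points. Assume that all saddles are non-degenerate, or that the flow is analytic near each saddle. Then the flow is mildly mixing on each quasi-minimal component on which it is ergodic.
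\end{enumerate}
\end{wn}

\begin{uw}
We do not prove Ratner's property itself for typical IETs. We bypass it and prove a stronger statement than the one it is used for. The full measure set in Theorem~\ref{main} does not contain the IETs of bounded type, but Theorem~\ref{mild} applies to them. In~\cite{KK} the roof may be regular at some discontinuities. Smooth flows do not require this generality (Section~\ref{se:roof}); see also Remark~\ref{subset}.
\end{uw}

Several ideas in the proof come from earlier work. Showing that a joining is a product by making it invariant under a relative time shift goes back to~\cite{Ra} and to the study of Chacon's map~\cite{JRS}. Approximating joinings by graphs of time-$t$ maps is in the spirit of King's weak closure theorem~\cite{Ki}; see~\cite{CE} for IETs. Convexity of Birkhoff sums is the source of shearing in~\cite{U09,KOZ}. Our Lemma~\ref{canc} is a version of Ulcigrai's cancellation estimate~\cite{U11}. That estimate was combined with rigidity times in~\cite{FKU}, and with degenerations to a rotation in~\cite{BU}. We prove the version we need from scratch.

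\section{Basic definitions}
Lebesgue measure of a set $A\subset\R$ is denoted by $|A|$.

\subsection{Special flows}
Let $T$ be an ergodic automorphism of $[0,1)$ preserving Lebesgue measure. Let $f$ be integrable, with $f\geq m>0$. Put $f^{(n)}=\sum_{0\leq j<n}f\circ T^j$ for $n\geq0$, and $f^{(n)}=-f^{(-n)}\circ T^n$ for $n<0$. The special flow $\cT$, whose maps we write as $T_t=T^f_t$, acts on $X=\{(x,s):0\leq s<f(x)\}$ by
\[
T_t(x,s)=(T^nx,\,s+t-f^{(n)}(x)),\qquad f^{(n)}(x)\leq s+t<f^{(n+1)}(x).
\]
It is ergodic for the probability measure $\mu=dx\,ds/\int f$. We always write $z=(x,s)$ and $z'=(x',s')$, and we say that $z$ lies \emph{over} $x$.

\subsection{Joinings}
A \emph{joining} of $\cT$ and a flow $\cS=(S_t)$ on $(Y,\nu)$ is a $(T_t\times S_t)$-invariant measure with marginals $\mu$ and $\nu$. The flows are \emph{disjoint} if $\mu\otimes\nu$ is the only joining. The ergodic components of a joining of ergodic flows are joinings. Self-joinings of $\cT$ form a compact metrizable space, in which $\rho_n\to\rho$ means that $\int F\otimes G\,d\rho_n\to\int F\otimes G\,d\rho$ for all $F,G\in L^2(\mu)$.

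The \emph{off-diagonal} joining $\Delta_t$ is the image of $\mu$ under $z\mapsto(z,T_tz)$. The flow has \emph{minimal self-joinings} if each ergodic self-joining is $\mu\otimes\mu$ or some $\Delta_t$.\footnote{For weakly mixing flows this implies the corresponding property of all orders~\cite{Ry}. We do not use this.} It has the \emph{FEJ property} if, for every ergodic $\cS$, every ergodic joining other than $\mu\otimes\nu$ has finitely supported conditional measures over $Y$.

The flow is \emph{mildly mixing} if there are no non-constant $F\in L^2(\mu)$ and $t_n\to\infty$ with $F\circ T_{t_n}\to F$ in $L^2$. This excludes non-constant eigenfunctions, so it implies weak mixing and the ergodicity of each $T_p$, $p\neq0$. The flow is \emph{partially rigid} if some limit of $\Delta_{t_n}$, with $t_n\to\infty$, dominates a positive multiple of $\Delta_0$.

\subsection{Interval exchange transformations}
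Let $\cA$ be an alphabet of $d\geq2$ letters, let $\pi=(\pi_0,\pi_1)$ be a pair of orderings of $\cA$, and let $\lambda\in\R_+^{\cA}$ have sum $1$. The IET $T=T_{\pi,\lambda}$ cuts $[0,1)$ into intervals $I_\alpha=[\ell_\alpha,r_\alpha)$ of lengths $\lambda_\alpha$, in the order $\pi_0$, and rearranges them by translations in the order $\pi_1$. The pair $\pi$ is \emph{irreducible} if the two orderings have no proper initial segments made of the same letters. We call the points of $D=\{\ell_\alpha:\alpha\in\cA\}\setminus\{0\}$ \emph{discontinuities}, whether or not $T$ jumps there.

For $n\geq1$, let $\cP_n$ be the family of maximal open intervals $J$ such that each of $J,TJ,\dots,T^{n-1}J$ lies in one of the intervals $(\ell_\alpha,r_\alpha)$. Let $J_n(x)$ be the element containing $x$. By induction on $n$, one of these $n$ images of $J$ has an endpoint in $D$. Thus
\begin{equation}\label{endpoint}
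\text{for each $J\in\cP_n$ there is $0\leq j<n$ with }\dist(T^jy,D)\leq|J|\text{ for all }y\in J.
\end{equation}
If $T$ is ergodic, it has no periodic points, and $\max_{J\in\cP_n}|J|\to0$. Indeed, an interval on which all iterates are translations meets one of its images, and therefore consists of periodic points.

\subsubsection{Rauzy--Veech induction}
We use the following standard facts; see~\cite{Ve,Vi}. Let $\pi$ be irreducible. For almost every $\lambda$, the map $T$ is ergodic and the induction defines an infinite path in the Rauzy diagram.

After $n$ steps one obtains the first return map to an initial subinterval. It exchanges $d$ intervals, with irreducible combinatorics, lengths $\lambda_\alpha(n)$ and return times $h_\alpha(n)$. The towers of heights $h_\alpha(n)$ over these intervals partition $[0,1)$, and each level lies in one $I_\beta$. For $n<n'$,
\[
\lambda(n)=B(n,n')\lambda(n'),\qquad h(n')=h(n)B(n,n').
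\]
Here $B(n,n')\in SL(d,\Z)$ depends only on the path and dominates the identity matrix entrywise. Its $(\alpha,\beta)$ entry counts the passages of tower $\beta$ of step $n'$ through tower $\alpha$ of step $n$. Up to a null set, the vectors $\lambda$ with a given initial path of length $n$ form the projective image of the whole simplex under $B(0,n)$. Each Rauzy diagram contains a finite path whose matrix has only positive entries.

Zorich~\cite{Zo} proved that his acceleration of the induction has an ergodic invariant probability measure equivalent to Lebesgue measure. He also proved that the logarithm of the norm of the matrix of one accelerated step is integrable.

\section{IETs with paired towers}\label{se:towers}
In this section we introduce the Diophantine condition behind Theorem~\ref{main} and show that it has full measure.

\begin{df}
Let $M>0$ and $0<\sigma<1$. An integer $q\geq1$ is \emph{$(M,\sigma)$-regular} for $T$ if, for every $x$, every $0\leq r\leq q$ and every interval $J\subset[0,1)$,
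\begin{equation}\label{reg}
\big|\#\{0\leq j<r:T^jx\in J\}-r|J|\big|\leq M(1+q|J|)^{1-\sigma}.
\end{equation}
\end{df}
Cutting orbits into blocks shows that, if $q$ is $(M,\sigma)$-regular and $K$ is a positive integer, then every integer in $[q/K,Kq]$ is $(K^2M,\sigma)$-regular.

\begin{df}
An \emph{$\vep$-tower} with parameters $(w,q,\delta)$ is a union $W$ of disjoint intervals $I,TI,\dots,T^{q-1}I$ of length $w$, called \emph{levels}. We require that each level lies in one $I_\alpha$, that $T^qy=y+\delta$ on $I$, and that
\[
q\geq1/\vep,\qquad qw\geq1-\vep,\qquad 0<|\delta|\leq\vep w.
\]
\end{df}

\begin{df}
The IET $T$ has \emph{paired towers} if there are $M,\sigma$ with the following property. For every $\vep>0$ there is $M'$ such that, for every $\vep'>0$, there exist an $\vep$-tower with parameters $(w,q,\delta)$ and an $\vep'$-tower with parameters $(w',q',\delta')$ for which $q$ is $(M,\sigma)$-regular, $q'$ is $(M',\sigma)$-regular, and
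\begin{equation}\label{pair}
w'/2\leq\delta\leq3w'/2.
\end{equation}
\end{df}
The model is a rotation with two consecutive large partial quotients.

\begin{pr}\label{full}
For every irreducible $\pi$ and almost every $\lambda$, the IET $T_{\pi,\lambda}$ has paired towers.
\end{pr}
\begin{proof}
Fix a path $\gamma$ with positive matrix $B_\gamma$, and let $b$ be its largest entry. Put $n_0=0$. Let $n_{k+1}$ be the first time at which an occurrence of $\gamma$ starting no earlier than $n_k$ is completed. We refer to step $n_k$ as \emph{stage $k$}, and write $\lambda^k=\lambda(n_k)$, $h^k=h(n_k)$ and $H_k=\max_\alpha h^k_\alpha$. Each $B(n_k,n_{k+1})$ ends with the factor $B_\gamma$. Therefore
\begin{equation}\label{bal}
h^k_\alpha\geq H_k/b,\qquad \sum_\alpha\lambda^k_\alpha\leq b/H_k,\qquad H_{k+1}\geq(1+1/b)H_k.
\end{equation}

By Zorich's theorem and the ergodic theorem, the number of disjoint occurrences of $\gamma$ grows at least linearly in the number of accelerated steps, while the heights grow at most exponentially. So there is a constant $A\geq1$ such that, almost surely, all $n_k$ are finite and $\log H_k-Ak\to-\infty$. Call $k$ \emph{good} if
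\[
H_k\leq e^{A(k-i)}H_i\qquad\text{for all }0\leq i\leq k.
\]
Every $k$ at which $\log H_k-Ak$ reaches a new minimum is good. Hence there are infinitely many good $k$.

\medskip\noindent
\emph{Step 1: if $k\geq4$ is good, then $H_k$ is $(M_0,\sigma)$-regular, where $M_0,\sigma$ depend only on $\gamma$ and $A$.}

Let $1\leq i\leq k/2$. The matrix $B(n_{k-2i},n_{k-i})$ contains $i$ factors $B_\gamma$. By Birkhoff's contraction theorem, its columns are within $O(\theta^i)$ of each other in Hilbert's projective metric, where $\theta=\theta(\gamma)<1$. We may assume that $\theta\geq(1+1/b)^{-1}$.

Divide column $\beta$ by $h^{k-i}_\beta$. The resulting vectors all have scalar product $1$ with $h^{k-2i}$, and $\lambda^{k-2i}$ is a convex combination of them. So their entries are those of $\lambda^{k-2i}$, up to factors $e^{O(\theta^i)}$. This means that an orbit climbing a tower of stage $k-i$, of height $h$, visits any union $U$ of levels of stage $k-2i$ exactly $e^{O(\theta^i)}h|U|$ times.

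Levels of stage $k-2i$ have length at most $be^{2Ai}/H_k$. Hence an interval $J$ lies between two unions of such levels whose measures differ by at most $2be^{2Ai}/H_k$. Similarly, an orbit segment of length $r\leq H_k$ lies between two concatenations of complete climbs of towers of stage $k-i$, whose lengths differ by at most $2H_{k-i}\leq2\theta^iH_k$. The left-hand side of~\eqref{reg} is therefore
\[
O(\theta^iL+e^{2Ai}),\qquad\text{where }L=1+H_k|J|\leq e^{2Ak}.
\]
Take $i=1+\lfloor(\log L)/(8A)\rfloor$, which is at most $1+k/4\leq k/2$. The bound becomes $O(L^{1-\sigma})$ with $\sigma=\min(1/2,|\log\theta|/(8A))$.

\medskip\noindent
\emph{Step 2: for each non-empty open subset $U$ of the simplex, almost surely there are infinitely many good $k$ at which the normalized vector $\lambda^k$ lies in $U$.}

Let $\cF_k$ be the $\sigma$-algebra generated by the path up to time $n_k$. The event that $k$ is good belongs to $\cF_k$. Given $\cF_k$, the normalized $\lambda^k$ has density proportional to $\langle h^k,\cdot\rangle^{-d}$ on the simplex. By~\eqref{bal}, it lies in $U$ with conditional probability at least some $c_U>0$.

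Let $E_j$ be the event that some good $k\geq j$ has this property. Then $\mathbb{P}(E_j\mid\cF_k)\geq c_U$ whenever $k\geq j$ is good. The atoms of $\cF_k$ shrink to points, by the contraction used in Step~1. So L\'evy's zero--one law gives $\mathbb{P}(E_j\mid\cF_k)\to1_{E_j}$ almost surely. Hence $\mathbb{P}(E_j)=1$ for all $j$.

\medskip\noindent
\emph{Step 3: construction of the towers.}

The pair of orderings at the end of $\gamma$ is irreducible. So there are letters $\alpha,\beta$ with $\alpha$ before $\beta$ in the first ordering and after $\beta$ in the second. For an integer $N\geq2$, let $\lambda^*_\alpha=1-1/N$ and $\lambda^*_\beta=1/N$, and let the other entries of $\lambda^*$ vanish. By Step~2, almost surely the following holds for all $N$ and all rational $\zeta>0$: there are arbitrarily large good $k$ at which the normalized $\lambda^k$ is within $\zeta$ of $\lambda^*$ in the $\ell^1$ norm.

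Take such a $k$, with $\zeta$ small in terms of $N$. Let $\widehat T$ be the induced map at stage $k$, rescaled to $[0,1)$. Up to errors of at most $\zeta$ in the endpoints and translations, $\widehat T$ moves its $\alpha$-interval $[0,1-1/N)$ by $1/N$, and its $\beta$-interval $[1-1/N,1)$ by $1/N-1$.

The first tower is the tower of $T$ over the $\alpha$-interval, of height $q=h^k_\alpha$. By~\eqref{bal}, its complement has measure at most $b(1/N+\zeta)$, and $0<\delta/w\leq3/N$. It is thus an $\vep$-tower once $N$ and $k$ are large. We fix such an $N$, depending only on $\vep$ and $b$.

For the second tower, let $I'=[(N+1)\zeta,\,1/N-(N+1)\zeta)$. For $0\leq i<N$ we have
\[
\widehat T^iI'\subset[i/N+\zeta,\,(i+1)/N-\zeta).
\]
These intervals are disjoint. The last one lies in the $\beta$-interval and the others in the $\alpha$-interval. Moreover, $\widehat T^N$ translates $I'$ by at most $N\zeta$, and this translation is non-zero because $T$ is ergodic. So we get a tower for $T$ over $I'$, of height $q'=(N-1)h^k_\alpha+h^k_\beta$, whose complement has measure at most $2bN(N+1)\zeta$. It is an $\vep'$-tower if $\zeta$ is small and $k$ is large. Since $\delta/w'\to1$ as $\zeta\to0$, we also get~\eqref{pair}.

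Finally, $q\in[H_k/b,H_k]$ and $q'\in[H_k/b,NH_k]$. By Step~1 we may take $M=b^2M_0$ and $M'=(bN)^2M_0$.
\end{proof}

\section{Special flow representation}\label{se:roof}
All roof functions are integrable, bounded below by some $m>0$, and of class $C^2$ on $(0,1)\setminus D$.

\begin{df}\label{atleast}
The roof $f$ has \emph{at least logarithmic singularities at the discontinuities of $T$} if, for some $c,C_0>0$,
\begin{equation}\label{convex}
f''(x)\geq c\,\dist(x,D)^{-2}-C_0\qquad\text{on }(0,1)\setminus D.
\end{equation}
\end{df}

\begin{df}\label{sym}
The roof $f$ has \emph{symmetric logarithmic singularities at the discontinuities of $T$} if
\[
f(x)=-C^+_\alpha\log(x-\ell_\alpha)-C^-_\alpha\log(r_\alpha-x)+g(x)\qquad\text{on each }(\ell_\alpha,r_\alpha),
\]
where:
\begin{enumerate}[(i)]
\item $C^\pm_\alpha\geq0$, with $C^+_\alpha>0$ if $\ell_\alpha\in D$ and $C^-_\alpha>0$ if $r_\alpha\in D$;
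\item $\sum_\alpha C^+_\alpha=\sum_\alpha C^-_\alpha$;
\item $g''(x)=O(\dist(x,\Sigma_f)^{-3/2})$, where $\Sigma_f\subset D\cup\{0,1\}$ is the set of points near which $f$ is unbounded.
\end{enumerate}
\end{df}
Such a roof satisfies~\eqref{convex}.

\paragraph{Flows on surfaces.}
It is shown in~\cite{KOZ} that each quasi-minimal component as in Corollary~\ref{surf}(ii) is a special flow over an IET with a roof as in Definition~\ref{atleast}. So that statement follows from Theorem~\ref{mild}.

Now let a flow in genus $\mathbf g\geq2$ have only simple saddles and no saddle connections. Choose a transversal segment whose endpoints are the first intersections of two outgoing separatrices with it, and parametrize it by the local Hamiltonian. The return map is an irreducible IET of $4\mathbf g-3$ intervals. All its discontinuities lie on incoming separatrices, and the return time $f$ is smooth up to both ends of the segment. By the isochore Morse lemma~\cite{CV}, on the two sides of a discontinuity $x_0$ we have
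\[
f(x)=-A(x)\log|x-x_0|+B_\pm(x),
\]
with $A,B_\pm$ smooth and $A(x_0)>0$. Hence $f$ satisfies Definition~\ref{sym}.

The lengths of the exchanged intervals are the periods of the closed $1$-form defining the flow, over a basis of the integral homology relative to the saddles. \emph{Typical} means that the period vector avoids a Lebesgue null set; see~\cite{U11,FKU}. There are countably many bases, and a typical minimal flow has no saddle connections. So Corollary~\ref{surf}(i) follows from Theorem~\ref{main} and Corollary~\ref{cons}.

\paragraph{Topology.}
Let $I^\circ$ be the set of points whose two-sided orbits avoid $D\cup\{0\}$. From now on we keep only the part of $X$ over $I^\circ$. We give it the topology of the quotient of $I^\circ\times\R$ by $(x,s+f(x))\sim(Tx,s)$. Then $X$ is separable and metrizable, and the flow is jointly continuous. On $\{0<s<f(x)\}$ the topology is that of the plane. A set that is compact in the coordinates $(x,s)$ is compact in $X$. Since the marginals are fixed, convergence of self-joinings is the same as weak convergence of measures on $X\times X$.

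A \emph{test function} is a Lipschitz function on $\R^2$ with compact support in
\[
\{(x,s):x\in(0,1)\setminus D,\ 0<s<f(x)\}.
\]
Test functions are dense in $L^2(\mu)$.

\section{Limits of off-diagonal joinings}\label{se:lim}
In this section $T$ is any ergodic IET and $f$ satisfies~\eqref{convex}.

\begin{df}
A Borel set $E\subset X\times X$ is \emph{thin} if $\{p\in\R:(z,T_pz')\in E\}$ is Lebesgue null for all $z,z'\in X$.
\end{df}

\begin{pr}\label{thin}
If $t_n\to\infty$ and $\Delta_{t_n}\to\rho$, then $\rho(E)=0$ for every thin set $E$.
\end{pr}

The proof uses two lemmas.

\begin{lm}\label{second}
For almost every $x$ and all sufficiently large $n$, we have $(f^{(n)})''\geq\frac c2|J_n(x)|^{-2}$ on $J_n(x)$.
\end{lm}
\begin{proof}
Let $\varphi=\min(\frac c2\dist(\cdot,D)^{-2},L)-C_0$, with $L$ so large that $\int\varphi>1$. This function is Lipschitz, and $f''\geq\varphi+\frac c2\dist(\cdot,D)^{-2}$. For almost every $x$ and large $n$, we have $\varphi^{(n)}(x)\geq n$ and $\Lip(\varphi)|J_n(x)|\leq1$. Then $\varphi^{(n)}\geq0$ on $J_n(x)$, and~\eqref{endpoint} completes the proof.
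\end{proof}

\begin{lm}\label{push}
Let $\psi$ be a positive $C^2$ function on an open interval $J$, with $\psi''\geq\frac c2|J|^{-2}$. Let $V\subset[e,\infty)$ be a Borel set with $|V|\leq\vep$. Then $|\psi^{-1}V|\leq4\sqrt{\vep/c}\,|J|$. If $\inf\psi\leq e-1$, then also $|\psi^{-1}V|\leq\vep\,|\psi^{-1}[e-1,e]|$.
\end{lm}
\begin{proof}
The function $\psi$ has one or two monotone branches, and $|\psi'|$ increases with $\psi$ on each. So the image of Lebesgue measure under $\psi$ has a non-increasing density on $(\inf\psi,\infty)$. This gives the second bound. It also gives $|\psi^{-1}V|\leq|\{\psi\leq\inf\psi+\vep\}|$, and the lower bound on $\psi''$ then yields the first.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thin}]
By regularity, we may assume that $E$ is compact in the coordinates $(x,s,x',s')\in\R^4$, and that $0<s,s'\leq H$ on $E$. Fix $\vep\in(0,1)$. We use the supremum norm on $\R^4$. For $\mathbf y\in\R^3$ and $\gamma>0$, put
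\[
V_\gamma(\mathbf y)=\{s'\in\R:\dist((\mathbf y,s'),E)<2\gamma\}.
\]
The section of $E$ over each $\mathbf y$ is a compact null set. If $\mathbf y_n\to\mathbf y$ and $\gamma_n\to0$, then $V_{\gamma_n}(\mathbf y_n)$ eventually lies in any given neighbourhood of that section. By compactness, there is $\gamma<1/2$ with $|V_\gamma(\mathbf y)|\leq\vep$ for all $\mathbf y$.

Let $U$ be the set of points of $X\times X$ with $s,s'>0$ at distance less than $\gamma$ from $E$. It is open, so $\rho(E)\leq\liminf\Delta_{t_n}(U)$.

Choose $n_0$ and a set $G\subset I^\circ$ with $|G|>1-\vep$ such that, for $x\in G$ and $n\geq n_0$, we have $|J_n(x)|<\gamma$ and the conclusion of Lemma~\ref{second} holds. For $0<s<H+1$ and $t>0$, let
\[
E_{s,t}=\{x\in G:\ s<f(x),\ f^{(n_0)}(x)\leq t,\ ((x,s),T_t(x,s))\in U\}.
\]
We show that $|E_{s,t}|=O(\sqrt\vep)$, with a constant depending only on $H,c,m$. This suffices: since $|\{f^{(n_0)}>t\}|\to0$ as $t\to\infty$, integration over $s$ gives $\rho(E)=O(\sqrt\vep)$.

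Choose a point $x_J$ in each $J\in\cP_n$. If $x\in E_{s,t}$, then $T_t(x,s)$ lies over $T^nx$ for some $n\geq n_0$. With $J=J_n(x)$ we have
\[
f^{(n)}(x)\in V_{n,J}:=s+t-V_\gamma(x_J,s,T^nx_J).
\]
The set $V_{n,J}$ has measure at most $\vep$ and lies in $[e,e+H+2]$, where $e=s+t-H-1$. Apply Lemma~\ref{push} to $f^{(n)}$ on each $J\in\cP_n$ meeting $G$. We use the second bound if $\inf_Jf^{(n)}\leq e-1$, and the first bound otherwise. Intervals with $\inf_Jf^{(n)}>e+H+2$ contribute nothing. Summing, we get
\begin{align*}
|E_{s,t}|\leq{}&\vep\sum_{n\geq n_0}\big|\{x:f^{(n)}(x)\in[e-1,e]\}\big|\\
&+4\sqrt{\vep/c}\sum_{n\geq n_0}\Big|\Big\{x:\inf_{J_n(x)}f^{(n)}\in[e-1,e+H+2]\Big\}\Big|.
\end{align*}
For fixed $x$, both $f^{(n)}(x)$ and $\inf_{J_n(x)}f^{(n)}$ increase by at least $m$ when $n$ increases by one. Hence each of the two sums is at most $1+(H+3)/m$.
\end{proof}

\subsection{Proof of Theorem~\ref{mild}}
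The flow has no periodic orbits, so the diagonal is thin. By Proposition~\ref{thin}, the flow is not partially rigid.

Suppose that $F$ is non-constant and that $F\circ T_{t_n}\to F$ with $t_n\to\infty$. We may take $F$ real, bounded and Borel, and assume that $\Delta_{t_n}\to\rho$. For each $\tau$, the function $F\circ T_\tau$ is rigid along the same sequence. Hence $F(T_\tau z)=F(T_\tau z')$ for $\rho$-almost every $(z,z')$.

Define $F_z\in L^\infty(\R)$ by $F_z(\tau)=F(T_\tau z)$. By ergodicity, $F_z$ is non-constant for almost every $z$. By Fubini's theorem, the set
\[
E=\{(z,z'):F_z=F_{z'}\text{ and $F_z$ is non-constant}\}
\]
has full $\rho$-measure. The periods of a non-constant element of $L^\infty(\R)$ form a discrete group. So $E$ is thin, which contradicts Proposition~\ref{thin}.\qed

\begin{uw}\label{subset}
Condition~\eqref{convex} was used only in Lemma~\ref{second}. If $T$ is of bounded type, the elements of $\cP_n$ have length at least $1/(Cn)$, and orbit segments of length $n$ are $C/n$-dense~\cite[Section~3]{KK}. The lemma then holds, with another constant, as soon as $f''$ is bounded below and $f''\geq c\,|x-x_0|^{-2}-C_0$ on one side of a single discontinuity $x_0$. So for bounded type, Theorem~\ref{mild} also allows singularities at only some discontinuities.
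\end{uw}

\subsection{A criterion for minimal self-joinings}
For an ergodic self-joining $\rho$, let $\Gen(\rho)$ be the set of pairs whose forward time averages under $T_t\times T_t$ converge weakly to $\rho$. It is a Borel set of full $\rho$-measure.

\begin{lm}\label{gen}
Let $\rho\neq\mu\otimes\mu$ be an ergodic self-joining. If $(z,z')$ and $(z,T_pz')$ both belong to $\Gen(\rho)$, then $p=0$.
\end{lm}
\begin{proof}
The map $\mathrm{Id}\times T_p$ is a homeomorphism commuting with the diagonal flow, so the assumption implies that it preserves $\rho$. If $p\neq0$, then $T_p$ is ergodic by Theorem~\ref{mild}. Averaging over its powers gives $\int F\otimes G\,d\rho=\int F\,d\mu\int G\,d\mu$, a contradiction.
\end{proof}

\begin{pr}\label{crit}
If every ergodic self-joining other than $\mu\otimes\mu$ lies in the closure of $\{\Delta_t:t\in\R\}$, then $\cT$ has minimal self-joinings.
\end{pr}
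\begin{proof}
Let $\rho=\lim\Delta_{t_n}$ be ergodic and different from $\mu\otimes\mu$. If $(t_n)$ has a bounded subsequence, then $\rho=\Delta_t$ for some $t$. Otherwise, after passing to a subsequence and exchanging the coordinates if necessary, $t_n\to+\infty$. By Lemma~\ref{gen}, $\Gen(\rho)$ is thin. This contradicts Proposition~\ref{thin}.
\end{proof}

\section{Proof of Theorem~\ref{main}}
By Proposition~\ref{full}, we may assume that $T$ is ergodic and has paired towers. Let $f$ be as in Definition~\ref{sym}. Section~\ref{idea} describes the mechanism and states two estimates. Section~\ref{proof} gives the main line of the proof, followed by the proofs of the lemmas.

\subsection{The idea of the proof}\label{idea}
Over an $\vep$-tower, the flow looks like a flow on a cylinder. An orbit makes turns and moves sideways by $\delta$ at each turn. The duration of a turn is a strictly convex function of the sideways position. Let $\rho\neq\mu\otimes\mu$ be an ergodic self-joining. We proceed in three steps.
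\begin{enumerate}[(A)]
\item The two points of a $\rho$-typical pair need almost the same time for a turn, since otherwise Lemma~\ref{gen} would fail. By convexity, they have almost the same sideways position.
\item Applied to two paired towers, this shows that one point is very close to the orbit of the other. The time lag $t$ is much shorter than the time needed to cross the first cylinder.
\item During that crossing the pair equidistributes both for $\rho$ and for $\Delta_t$. So $\rho$ is close to $\Delta_t$, and Proposition~\ref{crit} applies.
\end{enumerate}

Symmetry of the singularities is used only in the next lemma.

\begin{lm}\label{canc}
Let $q$ be $(M,\sigma)$-regular and let $\kappa>0$. Suppose that $y,Ty,\dots,T^{r-1}y$ are at distance at least $\kappa/q$ from $D\cup\{0,1\}$. Then $|(f')^{(r)}(y)|\leq C(r+q)$, where $C$ depends only on $T,f,M,\sigma,\kappa$.
\end{lm}

Let $W$ be an $\vep$-tower with base $I$ and parameters $(w,q,\delta)$. For $x\in W$, let $u(x)\in[0,1)$ be the distance from $x$ to the left end of its level, divided by $w$. We call it the \emph{position} of $x$, and we put $u(z)=u(x)$ for $z$ over $x$. Let
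\[
W(\kappa)=\{x\in W:\kappa\leq u(x)\leq1-\kappa\}.
\]
The map $T$ preserves the position, except that it adds $\delta/w$ on passing from the top level to the base. An orbit cannot leave $W$, forwards or backwards, from a position in $[\vep,1-\vep)$. As long as it stays in $W$, we have $T^{iq}x=x+i\delta$ and
\begin{equation}\label{move}
\Big|u(T^jx)-u(x)-\frac{j\delta}{qw}\Big|\leq\vep\qquad(j\in\Z).
\end{equation}
Let $a(u)$ be the value of $f^{(q)}$ at the point of $I$ with position $u$. Put $a_0=a(1/2)$ and $v=\delta/(a_0w)$. The number $v$ is the mean sideways speed of the flow.

\begin{lm}\label{tower}
Fix $M,\sigma$ and $0<\kappa<1/10$. Let $W$ be an $\vep$-tower with $(M,\sigma)$-regular height, where $\vep$ is small enough. The following hold, with implied constants depending only on $T,f,M,\sigma,\kappa$.
\begin{enumerate}[(a)]
\item We have $a''\geq c/10$ on $(0,1)$ and $a'=O(1)$ on $[\kappa,1-\kappa]$. Also $a_0\asymp q$ and $|v|\asymp|\delta|$.
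\item For $x\in W(\kappa)$, we have $f^{(q)}(x)=a(u(x))+O(\vep)$.
\item If the orbit of $z$ stays over $W(\kappa)$ between times $0$ and $\tau\in\R$, then
\[
u(T_\tau z)=u(z)+v\tau+O(\vep).
\]
It does stay there if $u(z)$ and $u(z)+v\tau$ lie in $[2\kappa,1-2\kappa]$.
\item Let $x,y\in I^\circ$ lie in the same level, with $|x-y|\leq|\delta|$. Suppose that $u(x)$ and $u(x)+v\tau$ lie in $[3\kappa,1-3\kappa]$. Then, for every test function $F$,
\[
F(T_\tau(x,0))-F(T_\tau(y,0))=O\big(\Lip(F)\,|x-y|\,(|\tau|+q)\big).
\]
\end{enumerate}
\end{lm}

\subsection{Proof}\label{proof}
\subsubsection{Core of the proof}
Fix an ergodic self-joining $\rho\neq\mu\otimes\mu$. Let $B=\{(x,s)\in X:s<m\}$, and let $\trho$ be the normalized restriction of $\rho$ to $B\times X$. Under $\trho$, the point $x$ is uniformly distributed, and the law of $x'$ is absolutely continuous. Define $\widetilde T$ on $B\times X$ by
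\[
\widetilde T(z,z')=(T_{f(x)}z,T_{f(x)}z')=((Tx,s),T_{f(x)}z').
\]
This map preserves $\trho$. Indeed, the diagonal flow is a special flow over the section $\{s=0\}\times X$, with roof $f(x)$. In these coordinates $\rho$ is the product of $ds$ and a measure invariant under the return map, and $\widetilde T$ is the return map at fixed height $s$.

Step (A) is the following lemma.

\begin{lm}\label{align}
For all $M,\sigma$ and $\eta>0$ there is $\vep>0$ such that every $\vep$-tower $W$ with $(M,\sigma)$-regular height satisfies
\[
\trho\{x,x'\in W\text{ and }|u(x)-u(x')|<\eta\}>1-\eta.
\]
\end{lm}

Fix a finite family $\cF$ of test functions and $0<\kappa<1/20$. For each $n$, apply the definition of paired towers with $\vep=1/n$; this gives a constant $M'_n$. Choose $\vep'\leq1/n$ so small that Lemma~\ref{align} holds with the data $M'_n$, $\sigma$ and $\eta=1/n$. We obtain an $\vep$-tower $W$ and an $\vep'$-tower $W'$, with position functions $u$ and $u'$. We omit the index $n$, and $o(\cdot)$ refers to $n\to\infty$.

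The height of $W$ is $(M,\sigma)$-regular with $M,\sigma$ independent of $n$. So Lemma~\ref{align} applies to $W$ as well, and both $u(x)-u(x')$ and $u'(x)-u'(x')$ tend to zero in measure. Below we apply Lemma~\ref{tower} only to $W$. Note that $\delta>0$ and $q=o(1/\delta)$.

By Egorov's theorem, there is a set $K_0$ with $\trho(K_0)>1-\kappa/2$ on which the time averages of $F\otimes G$, for $F,G\in\cF$, converge uniformly to $\int F\otimes G\,d\rho$. The measure of the event $\{u(x)\in[4\kappa,5\kappa]\}$ tends to $\kappa$. So for large $n$ we can choose a pair $(z,z')\in K_0$ with $x,x'\in W\cap W'$ and
\begin{equation}\label{choice}
\begin{aligned}
u(x)&\in[4\kappa,5\kappa],& u(x')-u(x)&=o(1),\\
u'(x)&\in[\vep',1-\vep'),& u'(x')-u'(x)&=o(1).
\end{aligned}
\end{equation}
The next two lemmas are steps (B) and (C).

\begin{lm}\label{lag}
There is an integer $r=o(1/\delta)$ such that $T^rx$ and $x'$ lie in the same level of $W$, and $|T^rx-x'|=o(\delta)$.
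\end{lm}

\begin{lm}\label{approx}
Let $t=f^{(r)}(x)+s'-s$. For $F,G\in\cF$,
\[
\Big|\int F\otimes G\,d\rho-\int F\otimes G\,d\Delta_t\Big|\leq2\omega(\kappa)\|F\|_\infty\|G\|_\infty+o(1),
\]
where $\omega(\kappa)=\sup\{\int_Af/\int f:|A|\leq10\kappa\}$.
\end{lm}

Since $f$ is integrable, $\omega(\kappa)\to0$ as $\kappa\to0$. As $\cF$ and $\kappa$ are arbitrary, $\rho$ lies in the closure of $\{\Delta_t:t\in\R\}$. Theorem~\ref{main} now follows from Proposition~\ref{crit}. It remains to prove the five lemmas of this section.

\subsubsection{Proof of Lemma~\ref{canc}}
Cutting the orbit into blocks, we may assume that $r\leq q$. Let $t_0=\min_\alpha\lambda_\alpha$. For $0<t<t_0$, let $N^+_\alpha(t)$ and $N^-_\alpha(t)$ count the visits of $y,\dots,T^{r-1}y$ to $(\ell_\alpha,\ell_\alpha+t)$ and to $(r_\alpha-t,r_\alpha)$, respectively. These numbers vanish for $t\leq\kappa/q$.

Definition~\ref{sym} gives $g'=O(\dist(\cdot,D\cup\{0,1\})^{-1/2})$. For $\xi>0$ we have
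\[
\xi^{-1}=\int_0^{t_0}1_{\xi<t}\,\frac{dt}{t^2}+O(1),\qquad
\xi^{-1/2}=\frac12\int_0^{t_0}1_{\xi<t}\,\frac{dt}{t^{3/2}}+O(1).
\]
Therefore
\begin{multline*}
|(f')^{(r)}(y)|\leq\int_0^{t_0}\Big|\sum_\alpha\big(C^-_\alpha N^-_\alpha(t)-C^+_\alpha N^+_\alpha(t)\big)\Big|\frac{dt}{t^2}\\
+O\Big(\int_0^{t_0}\sum_\alpha\big(N^+_\alpha(t)+N^-_\alpha(t)\big)\frac{dt}{t^{3/2}}\Big)+O(q).
\end{multline*}
By~\eqref{reg}, $N^\pm_\alpha(t)=rt+O((1+qt)^{1-\sigma})$. In the first integral the terms $rt$ cancel, by symmetry. What remains is bounded by a constant times
\[
\int_{\kappa/q}^\infty(1+qt)^{1-\sigma}\frac{dt}{t^2}=q\int_\kappa^\infty(1+t)^{1-\sigma}\frac{dt}{t^2}=O(q).
\]
In the second integral $N^\pm_\alpha(t)=O(qt)$, so it is also $O(q)$.\qed

\subsubsection{Proof of Lemma~\ref{tower}}
Let $x,y$ lie in the same level, and suppose that their iterates between times $0$ and $j\in\Z$ stay in $W(\kappa/2)$. Then the segment joining them is moved by translations, and it stays at distance at least $\kappa w/2\geq\kappa/(4q)$ from $D\cup\{0,1\}$. By Lemma~\ref{canc},
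\begin{equation}\label{shadow}
T^jx-T^jy=x-y,\qquad f^{(j)}(x)-f^{(j)}(y)=O\big(|x-y|(|j|+q)\big).
\end{equation}

\paragraph{Proof of (a).}
The bound on $a'$ follows from~\eqref{shadow} and $qw\leq1$.

Let $J\in\cP_q$ contain the interior of $I$. We claim that $|J|\leq3w$. Otherwise $J$ contains the interior of $I+w$ or of $I-w$; say the former. Up to endpoints, the intervals $T^j(I+w)=T^jI+w$, $0\leq j<q$, are disjoint and have total length $qw$. The one adjacent to the rightmost level of $W$ misses $W$. Each point of any of the others is mapped into that one by some $T^i$ with $|i|<q$. But these iterates keep in $W$ every point of position in $[\vep,1-\vep)$. So the intervals meet $W$ in measure at most $2\vep$, and $1-\vep\leq qw\leq3\vep$. This is false for $\vep<1/4$, which proves the claim.

By~\eqref{endpoint} and~\eqref{convex}, we get $a''\geq c/9-C_0qw^2\geq c/10$, since $qw^2\leq w\leq\vep$. By Jensen's inequality,
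\[
mq\leq a_0\leq\int_0^1a(u)\,du\leq\frac1w\int f.
\]
Hence $a_0\asymp q$ and $|v|\asymp|\delta|$.

\paragraph{Proof of (b).}
Write $x=T^jy$ with $y\in I$ and $0\leq j<q$. The cocycle identity and~\eqref{shadow} give
\[
f^{(q)}(x)-f^{(q)}(y)=f^{(j)}(y+\delta)-f^{(j)}(y)=O(|\delta|q)=O(\vep).
\]

\paragraph{Proof of (c).}
By (a) and (b), $f^{(q)}=a_0+O(1)$ on $W(\kappa)$. In particular, $f=O(q)$ there. Suppose that $T_\tau z$ lies over $T^jx$ and that the orbit has stayed over $W(\kappa)$. Then $|j|=O(1/|\delta|)$ by~\eqref{move}. Splitting the orbit into complete turns and a remainder, we get
\[
\tau=f^{(j)}(x)+O(q)=\frac{ja_0}{q}+O\Big(\frac{|j|}{q}+q\Big).
\]
Since $1/q\leq\vep$ and $|\delta|q\leq\vep$, this gives $v\tau=j\delta/(qw)+O(\vep)$. The formula now follows from~\eqref{move}. The last assertion follows from the formula, because the position changes by at most $\vep$ at each step.

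\paragraph{Proof of (d).}
We have
\[
F(T_\tau(x,0))=\sum_{j\in\Z}F\big(T^jx,\tau-f^{(j)}(x)\big).
\]
The only term that can be non-zero is the one for which $T_\tau(x,0)$ lies over $T^jx$. The same holds for $y$. So at most two indices $j$ contribute to the difference, and both satisfy $|j|\leq|\tau|/m+1$.

Consider either index. By (c), up to that index one of the two orbits has positions within $O(\vep)$ of $[3\kappa,1-3\kappa]$. The other orbit then follows it in the same levels, at distance $|x-y|\leq\vep w$. Thus~\eqref{shadow} applies to both indices, and the estimate follows.\qed

\subsubsection{Proof of Lemma~\ref{align}}
Consider any sequence of $\vep_n$-towers with $\vep_n\to0$ and $(M,\sigma)$-regular heights. We may assume that $\delta$ has constant sign, and we omit the index $n$. It suffices to show that $u(x)-u(x')\to0$ in measure $\trho$. The laws of $x$ and $x'$ are absolutely continuous and do not depend on $n$. Hence
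\begin{equation}\label{mass}
\lim_{\kappa\to0}\limsup_{n\to\infty}\trho\{x\notin W(\kappa)\text{ or }x'\notin W(\kappa)\}=0.
\end{equation}

\paragraph{The times of a turn agree.}
Let $R=f^{(q)}(x)-f^{(q)}(x')$. By Lemma~\ref{tower}(a),(b) and~\eqref{mass}, the sequence of laws of $R$ is tight. Suppose that $R$ does not tend to zero in measure. Then there are a compact set $P\subset\R\setminus\{0\}$ and $\kappa,\eta>0$ such that, along a subsequence,
\[
\trho\{R\in P\text{ and }x,x'\in W(\kappa)\}\geq3\eta.
\]
Choose $K\subset\Gen(\rho)\cap(B\times X)$, compact in coordinates, with $\trho(K)>1-\eta$. Since $\widetilde T$ preserves $\trho$, the above event contains a pair $(z_n,z'_n)\in K$ whose image under $\widetilde T^q$ is also in $K$. This image is
\[
\big((x_n+\delta,s_n),\ T_{R_n+s'_n}(x'_n+\delta,0)\big),
\]
where $R_n\in P$ is the value of $R$ at the pair. Pass to a subsequence along which $(z_n,z_n')\to(z,z')\in K$ in coordinates and $R_n\to p\in P$. Since $\delta\to0$, the images converge to $(z,T_pz')$. So this pair also belongs to $K$, contrary to Lemma~\ref{gen}.

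Thus $R\to0$ in measure. By Lemma~\ref{tower}(b) and~\eqref{mass},
\begin{equation}\label{first}
a(u(x))-a(u(x'))\to0\quad\text{in measure}.
\end{equation}

\paragraph{The positions agree.}
Fix a small $\kappa>0$, and let $k=\lfloor\kappa w/|\delta|\rfloor$. Let $\kappa_*=\pm\kappa$ have the sign of $\delta$. We work on the event that $x,x'\in W(4\kappa)$.

The map $\widetilde T^{kq}$ moves both points along the flow for the same time $\tau=f^{(kq)}(x)$. The position of the first point becomes $u(x)+k\delta/w=u(x)+\kappa_*+o(1)$. Applying Lemma~\ref{tower}(c) to $z$, we get $v\tau=\kappa_*+o(1)$. Applying it to $z'$, we see that the position of the second point becomes $u(x')+\kappa_*+o(1)$.

Now $\widetilde T^{kq}$ preserves $\trho$, and the functions $a$ are uniformly Lipschitz on $[\kappa,1-\kappa]$. So~\eqref{first} implies that, on our event,
\begin{equation}\label{shifted}
a(u(x)+\kappa_*)-a(u(x')+\kappa_*)\to0\quad\text{in measure}.
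\end{equation}
Since $a''\geq c/10$, the left-hand sides of~\eqref{first} and~\eqref{shifted} differ by at least $\frac{c\kappa}{10}|u(x)-u(x')|$. Hence $u(x)-u(x')\to0$ in measure on this event. Letting $\kappa\to0$ and using~\eqref{mass} completes the proof.\qed

\subsubsection{Proof of Lemma~\ref{lag}}
Let $x$ and $x'$ lie in the levels $T^jI$ and $T^{j'}I$ of $W$. Let $i$ be an integer nearest to $(u(x')-u(x))w/\delta$, and put $r=j'-j+iq$. By~\eqref{choice}, $i=o(w/\delta)$, so $r=o(1/\delta)$. The point $T^rx=T^{j'-j}x+i\delta$ lies in the level of $x'$, and
\[
|T^rx-x'|\leq\delta/2.
\]

We improve this bound using $W'$. By~\eqref{pair}, $q'\geq(1-\vep')/(2\delta)$, so $|r|<q'$ for large $n$. Hence $T^rx\in W'$ and $|u'(T^rx)-u'(x)|\leq\vep'$. By~\eqref{choice},
\[
u'(T^rx)-u'(x')=o(1).
\]
So the left ends of the levels of $W'$ containing $T^rx$ and $x'$ are at distance at most $\delta/2+o(w')\leq(3/4+o(1))w'$. Distinct levels of $W'$ are disjoint intervals of length $w'$. Therefore these two levels coincide, and $|T^rx-x'|=o(w')=o(\delta)$.\qed

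\subsubsection{Proof of Lemma~\ref{approx}}
By~\eqref{move}, the iterates of $x$ between times $0$ and $r$ have positions $u(x)+o(1)$. Lemma~\ref{tower}(c) then gives $vf^{(r)}(x)=o(1)$. Since $s,s'=O(q)$, we have
\begin{equation}\label{tsmall}
t=o(1/\delta).
\end{equation}

Let $y_0\in I$ be the point with position $u(x)$. Put
\[
k=\lfloor(1-9\kappa)w/\delta\rfloor,\qquad y_i=y_0+i\delta\quad(0\leq i\leq k),\qquad L=f^{(kq)}(y_0).
\]
All the $y_i$ lie in $W(4\kappa)$. By Lemma~\ref{tower}(c), $vL=1-9\kappa+o(1)$. So $L\asymp1/\delta$, and in particular $L\to\infty$. Since $(z,z')\in K_0$,
\begin{equation}\label{av}
\int F\otimes G\,d\rho=\frac1L\int_0^LF(T_\tau z)\,G(T_\tau z')\,d\tau+o(1).
\end{equation}

\paragraph{Replacing $z'$ by $T_tz$.}
We have $T_\tau z'=T_{\tau+s'}(x',0)$ and $T_{\tau+t}z=T_{\tau+s'}(T^rx,0)$. For $0\leq\tau\leq L$ and large $n$, both $u(x')$ and $u(x')+v(\tau+s')$ lie in $[3\kappa,1-3\kappa]$. Lemma~\ref{lag} and Lemma~\ref{tower}(d) give, uniformly in $\tau$,
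\[
G(T_\tau z')-G(T_{\tau+t}z)=o(\delta)\cdot O(L+q)=o(1).
\]
For $y\in I\cap I^\circ$, define
\[
\Psi(y)=\int_0^{f^{(q)}(y)}\Phi(T_\tau(y,0))\,d\tau,\qquad\text{where }\Phi=F\cdot(G\circ T_t).
\]
The flow takes $(y_0,0)$ to $z$ in time $O(q)=o(L)$. So~\eqref{av} becomes
\begin{equation}\label{riem}
\int F\otimes G\,d\rho=\frac1L\sum_{i=0}^{k-1}\Psi(y_i)+o(1).
\end{equation}

\paragraph{Replacing the sum by an integral.}
Let $y\in[y_i,y_{i+1}]\cap I^\circ$ and $0\leq\tau\leq f^{(q)}(y_i)$. By~\eqref{tsmall}, both $\tau$ and $\tau+t$ are $o(1/\delta)$. Apply Lemma~\ref{tower}(d) to $F$ at time $\tau$, and to $G$ at time $\tau+t$. We get
\[
\Phi(T_\tau(y,0))-\Phi(T_\tau(y_i,0))=\delta\cdot o(1/\delta)=o(1).
\]
Also $f^{(q)}(y)-f^{(q)}(y_i)=o(1)$, by Lemma~\ref{tower}(a). Hence $\Psi(y)=\Psi(y_i)+o(q)$, uniformly in $i$ and $y$. Since $k\delta q\leq1$, integration gives
\[
\delta\sum_{i=0}^{k-1}\Psi(y_i)=\int_{y_0}^{y_k}\Psi(y)\,dy+o(1),\qquad
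\delta L=\int_{y_0}^{y_k}f^{(q)}(y)\,dy+o(1).
\]
Let $Z$ be the part of $X$ over $\bigcup_{0\leq j<q}T^j[y_0,y_k]$. Up to the common factor $\int f$, the two integrals on the right are $\int_Z\Phi\,d\mu$ and $\mu(Z)$. For large $n$ the base of $Z$ has measure at least $1-10\kappa$. So $\mu(Z)$ is bounded away from zero, and $1-\mu(Z)\leq\omega(\kappa)$. By~\eqref{riem},
\[
\int F\otimes G\,d\rho=\frac1{\mu(Z)}\int_Z\Phi\,d\mu+o(1).
\]
The average of $\Phi$ over $Z$ differs from $\int\Phi\,d\mu=\int F\otimes G\,d\Delta_t$ by at most $2(1-\mu(Z))\|\Phi\|_\infty$. This proves the lemma, and with it Theorem~\ref{main}.\qed

\section{Proof of Corollary~\ref{cons}}
Parts (i) and (ii) are standard consequences of minimal self-joinings; see~\cite{JR}. We include the argument, since (iii) uses it. The scaling argument in (iii) follows~\cite{FL09b,Ku}. We write $L^2_0$ for the functions of zero mean.

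\paragraph{Proof of (i).}
Let $\rho\neq\mu\otimes\nu$ be an ergodic joining of $\cT$ with an ergodic flow on $(Y,\nu)$. Let $\rho_y$ be its conditional measures on $X$, and put $\Pi F(y)=\int F\,d\rho_y$. The self-joining $\widehat\rho=\int\rho_y\otimes\rho_y\,d\nu(y)$ satisfies $\int F\otimes\overline F\,d\widehat\rho=\|\Pi F\|^2$. Since $\Pi$ does not vanish on $L^2_0$, we have $\widehat\rho\neq\mu\otimes\mu$. By Theorem~\ref{main} and the ergodic decomposition,
\[
\widehat\rho=(1-c_0)\,\mu\otimes\mu+\int\Delta_p\,dP_0(p),
\]
where $P_0$ is a measure on $\R$ of mass $c_0>0$.

For an interval $A\subset\R$, the function $(z,y)\mapsto\rho_y(\{T_pz:p\in A\})$ is invariant. So it is $\rho$-almost everywhere equal to its integral, which is $P_0(A)$. Thus, for $\rho$-almost every $(z,y)$, the restriction of $\rho_y$ to the orbit of $z$ is the image of $P_0$ under $p\mapsto T_pz$. The same then holds at $(T_pz,y)$ for $P_0$-almost every $p$. Hence $P_0$ is invariant under translation by $P_0$-almost every $p$. As $P_0$ is finite, it is concentrated at $0$.

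Consequently, almost every $\rho_y$ consists of atoms of mass $c_0$. This proves (i), and it also shows that
\begin{equation}\label{scalar}
\Pi^*\Pi=c_0\,\mathrm{Id}\qquad\text{on }L^2_0(\mu).
\end{equation}

\paragraph{Proof of (ii).}
The graph of an automorphism commuting with $\cT$ carries an ergodic self-joining, which must be some $\Delta_t$. If $\rho$ is the graph joining of $\cT$ with a non-trivial factor, then $\Pi^*\Pi$ is the conditional expectation onto that factor. This is a projection. So $c_0=1$ in~\eqref{scalar}, and the factor is the whole system.

\paragraph{Proof of (iii).}
We may assume that $\xi'=1$ and $0<|\xi|<1$. Let $U_tF=F\circ T_t$ on $L^2_0(\mu)$. Let $\mathcal K$ be the set of weak limits of $U_{t_n}$ with $|t_n|\to\infty$. It is weakly closed, and $\mathrm{Id}\notin\mathcal K$ by Theorem~\ref{mild}.

We first show that $\mathcal K$ contains $\int U_p\,dP(p)$ for some probability measure $P$. Take $\vep_n$-towers with $\vep_n\to0$ and $(M,\sigma)$-regular heights. Let $t_n$ be their numbers $a_0$, so that $t_n\to\infty$. We may assume that $\Delta_{t_n}$ converges to some $\rho_\infty$. By Lemma~\ref{tower}, for $x\in W(\kappa)$ and large $n$,
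\[
T_{t_n}(x,s)=T_{p+s}(T^qx,0),\qquad\text{where }|p|=|a_0-f^{(q)}(x)|\leq C_\kappa.
\]
Given $\eta>0$, choose $\kappa$ small and $K\subset X$ compact in coordinates, with $\mu(K)$ close to $1$. For $\gamma>0$, the set
\[
Q_\gamma=\big\{((x,s),T_p(y,s)):(x,s),(y,s)\in K,\ |x-y|\leq\gamma,\ |p|\leq C_\kappa\big\}
\]
is compact. Since $T^q\to\mathrm{Id}$ in measure, we have $\Delta_{t_n}(Q_\gamma)\geq1-\eta$ for large $n$. Hence $\rho_\infty(Q_\gamma)\geq1-\eta$ for all $\gamma$. Letting $\gamma\to0$ and then $\eta\to0$, we see that $\rho_\infty$ is carried by pairs lying on a common orbit. By Theorem~\ref{main}, $\rho_\infty=\int\Delta_p\,dP(p)$, as required.

Now suppose that $\cT$ and $(T_{\xi t})_{t\in\R}$ have an ergodic joining other than the product. Its operator $\Pi$ satisfies $\Pi U_t=U_{\xi t}\Pi$. Both flows have minimal self-joinings, so~\eqref{scalar} applies to $\Pi$ and to $\Pi^*$. Hence $\Pi$ is invertible on $L^2_0$, and conjugation by $\Pi$ maps $\mathcal K$ into itself. It follows that $\int U_{\xi^np}\,dP(p)\in\mathcal K$ for all $n\geq0$. These operators converge to $\mathrm{Id}$, a contradiction.\qed

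\end{document}
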